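\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathbf d}
\newcommand{\DD}{\mathbf D}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}

\title{On stability and well-posedness for the Einstein equations\\ with two time dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that flat space of signature $(2,2)$ is nonlinearly stable as a solution of the Einstein vacuum equations. No symmetry, self-duality or analyticity is assumed. Every small solution of the linearized equations, in a weighted Sobolev class, gives rise to a global Ricci-flat metric. This metric is geodesically complete, and its curvature decays at least like the inverse of the distance. Conversely, every small Ricci-flat metric of the class is determined by a linearized solution, on which it depends continuously. The proof replaces the ill-posed Cauchy problem by a nonlocal condition under which the ultrahyperbolic operator becomes coercive.

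\smallskip\noindent\emph{Keywords:} ultrahyperbolic equation, Einstein equations, split signature, nonlocal constraint.
\end{abstract}

\section{Introduction}

The vacuum field equation
\[
\mathrm{Ric}(g)=0
\]
makes sense for a metric of any signature. With three space dimensions and one time dimension its flat solution is stable, by the theorem of Christodoulou \& Klainerman (1993), which Lindblad \& Rodnianski (2010) reproved in wave coordinates. Both proofs evolve Cauchy data with the help of a positive energy. With two time dimensions the energy is indefinite and the Cauchy problem is ill-posed. This is the usual reason for dismissing such theories as unstable and unpredictive (Tegmark 1997).

Craig \& Weinstein (2009) showed that for a free field the objection can be met. If the Cauchy data of the ultrahyperbolic equation obey a nonlocal constraint, the solution is global, unique and stable. Their constraint restricts the support of a Fourier transform, so it survives neither a nonlinear term nor a change of the metric. Their work therefore leaves open whether an interacting theory with two times, and gravity above all, can be stable. We show here that the Einstein equations in two space and two time dimensions are. Near flat space, their global solutions form a graph over the global solutions of the linearized equations.

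This signature has a long history. John (1938) solved the linear equation by the X-ray transform. Well-posed linear problems with data on a cone or at infinity were found by Blagoveshchenskii (1964) and Demchenko (2024). LeBrun \& Mason (2007) and Mason (2023) constructed global \emph{self-dual} metrics from holomorphic discs, using the integrability of that subsystem. Asymptotically flat metrics with both chiralities of curvature are the setting for $(2,2)$ scattering theory (Atanasov \emph{et al.}\ 2021), but we know of no earlier existence theorem for general metrics of this kind.

Our notation is as follows. Points are $z=(x,y)\in\R^2\times\R^2$, indices are moved with $\eta=|dx|^2-|dy|^2$, and $\Box=\triangle_x-\triangle_y$. The symbol $|\cdot|$ always denotes a Euclidean norm. A metric $g$ near $\eta$ is described by the symmetric tensor $h$ given by
\[
\sqrt{|\det g|}\,g^{\mu\nu}=\eta^{\mu\nu}+h^{\mu\nu},\qquad\text{and we set}\quad W^\nu(h)=(\dv h)^\nu=\p_\mu h^{\mu\nu}.
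\]
By the identity of Landau \& Lifshitz (1975, \S96), the Einstein tensor density $\mathcal G=2|\det g|\,G^{\mu\nu}$ is
\begin{gather}
\mathcal G(h)=Lh+\p(h\p h)+h*\p W+Q(h)(\p h,\p h),\label{einstein}\\
(Lh)^{\mu\nu}=\Box h^{\mu\nu}-\p^\mu W^\nu-\p^\nu W^\mu+\eta^{\mu\nu}\p_\alpha W^\alpha.\nonumber
\end{gather}
Here $\p(H\p u)$ means $\p_\alpha(H^{\alpha\beta}\p_\beta u)$, a star is a bilinear expression with constant coefficients, and $Q(h)$ is a sum of contractions with $\eta+h$ and its inverse. The linearized equation is $Lh=0$, and $\dv Lh=0$ for every $h$.

The method starts from an identity for the vector field $X=x\cdot\p_x-y\cdot\p_y$:
\begin{equation}\label{basic}
-\int(\Box Xw)\,w\,dz=\int|\p w|^2\,dz .
\end{equation}
The third order operator $\Box X$ is thus coercive, and it remains so when the metric is perturbed. We therefore seek solutions of the form $u_0+Xw$, where $u_0$ is a free solution. Informally, this prescribes the integrals of the Fourier transform of the solution along a family of hyperbolas, each of which crosses the characteristic cone once. For a free solution these integrals carry the same information as the constrained data of Craig and Weinstein.

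The positivity in \eqref{basic} is that of a Morawetz multiplier, or of a conjugate operator in the sense of Mourre (1981). Applying such a multiplier to an auxiliary unknown resembles the method of Didenko for equations of mixed type (see Lupo \emph{et al.}\ 2007). Four dimensions are critical for quadratic interactions, and to handle them we borrow several Lorentzian ideas: the vector fields of Klainerman (1985), the recovery of boosts from the equation (Klainerman \& Sideris 1996), the weak null structure found by Lindblad and Rodnianski, and the observation of Hintz (2023) that a zeroth order change of gauge removes a logarithmic divergence. There is also a new difficulty. Null infinity is connected, and there is no exterior region in which the long range part of the metric is known in advance. That part is generated by the radiation, and it deflects the radiation in turn. We control this loop by a sharp trace estimate on the light cone and a linearized change of coordinates.

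The paper is organized as follows. Section 2 states the main theorems. Section 3 gives three estimates for the ultrahyperbolic equation, and section 4 treats the nonlinear terms near the light cone. In section 5 we solve the linear problem with variable coefficients, and in section 6 the Einstein equations. Section 7 proves geodesic completeness and gives examples with full holonomy.

\section{The problem for small metrics}

Put
\[
\rho=(1+|z|^2)^{1/2},\qquad q=\frac{|x|^2-|y|^2}{\rho},\qquad\jq=(1+q^2)^{1/2}.
\]
The letter $Z$ denotes any of the fields $\p_\alpha$, $\Omega_{\alpha\beta}=z_\alpha\p_\beta-z_\beta\p_\alpha$ and $S=z^\alpha\p_\alpha$, acting on components. The list of all $Z^If$ with $|I|\le n$ is written $Z^{\le n}f$. The $\Omega_{\alpha\beta}$ consist of two rotations $\Omega_x,\Omega_y$ and four boosts $B$. The letter $T$ denotes any of $S,\Omega_x,\Omega_y$. These three fields commute with each other and with $X$. If $\tau_\sigma$ is the flow of $T$, let
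\[
D_\sigma f=\frac{f\circ\tau_\sigma-f}{\sigma},\qquad
|\DD f|^2=|f|^2+|\p f|^2+\sum_T\int_0^1|D_\sigma f|^2\,d\sigma .
\]
The last term measures half a derivative along the fields $T$. We write $\|\cdot\|$ for the norm of $L^2(\R^4)$, and $\|\cdot\|_{(R)}$ for the $L^2$ norm on the shell $\{R\le\rho<2R\}$, where $R=1,2,4,\dots$.

Fix an integer $N\ge30$, and let $m=N-8$ and $\kappa=1/20$. Three small positive constants are chosen in this order: $\delta$ depending on $N$, then $\gamma$, then $\eps_0$. Define
\[
\|f\|_{E^n}=\|\rho^{-1-\delta}Z^{\le n}f\|+\|\rho^{-1/2-\delta}\DD Z^{\le n-1}f\|,\qquad
\|f\|_{A^n}=\sup_RR^{-1/2}\|Z^{\le n}f\|_{(R)} .
\]
Note that $\|f\|_{E^n}+\|f\|_{A^n}\lesssim\|\rho^{-1/2}Z^{\le n}f\|$.

\begin{definition}
For a real symmetric tensor field $h$ let
\[
\Phi(h)=z_\mu z_\nu h^{\mu\nu},\qquad
\dd h=\Bigl(\p h,\ \frac h\rho,\ \frac{\Phi(h)}{\rho^2\jq},\ \rho\,\p W(h)\Bigr),
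\]
and for $n\ge N-1$ let
\[
\|h\|_n=\|\dd h\|_{E^n}+\|\dd h\|_{A^m}+\sup\frac{|Z^{\le m}\Phi(h)|}{\rho^{1-\kappa}+\rho^{1/2}|q|}.
\]
\end{definition}

This norm admits radiation of size $1/\rho$ along the cone $q=0$. The terms with $W$ and $\Phi$ say that the coordinates are asymptotically harmonic and that this cone is asymptotically null. Section 7 shows that the norm is finite for every linearized solution in harmonic gauge whose Fourier amplitude is smooth and compactly supported away from zero.

In section 6 we construct a linear projection $\Pi$ onto solutions of $Lh=0$. It depends only on flat space and the constants above. The tensor $\Pi h$ serves as the data of $h$.

\begin{theorem}\label{thm1}
Let $Lh_0=0$ and $\|h_0\|_{N+1}\le\eps_0$. Then there is a Ricci-flat metric of signature $(2,2)$ on $\R^4$ whose tensor $h$ satisfies
\[
\Pi h=h_0,\qquad\|h-h_0\|_N\le C\|h_0\|_{N+1}^2 .
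\]
\end{theorem}

The next theorem says that every small Ricci-flat metric has such data, and is determined by them in a stable way.

\begin{theorem}\label{thm2}
If $\mathcal G(h)=0$ and $\|h\|_N\le2\eps_0$, then $\Pi h$ is defined, and $\|h-\Pi h\|_{N-1}\le C\|h\|_N^2$. Any two such solutions satisfy
\[
\|\dd(h-h')\|_{E^1}\le C\|\dd(\Pi h-\Pi h')\|_{E^2}.
\]
In particular the solution of Theorem \ref{thm1} is the only one with $\Pi h=h_0$ and $\|h\|_N\le2\eps_0$.
\end{theorem}

\begin{theorem}\label{thm3}
These metrics are of class $C^{N-2}$, and all their geodesics are complete. With $\eps=\|h\|_N$,
\[
|g-\eta|\le C\eps\rho^{-1/2},\qquad|\p g|\le C\eps\rho^{-1}\jq^{-1/2},\qquad|\mathrm{Riem}(g)|\le C\eps\rho^{-1}\jq^{-3/2}.
\]
\end{theorem}

As is usual for quasilinear equations, the Lipschitz estimate is in a lower norm. The regularity is finite but arbitrarily high, with $\eps_0$ depending on $N$. The data $\Pi h$ are nonlocal, and we make no claim that $h$ is determined by its own trace on a hyperplane.

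\section{The ultrahyperbolic equation with variable coefficients}

\subsection{Vector fields and weighted spaces}

A \emph{coefficient}, denoted $c$, is a smooth function with every $Z^Ic$ bounded. A \emph{symbol} satisfies the stronger bounds $|\p^\alpha c|\lesssim\rho^{-|\alpha|}$. Multiplication by a coefficient preserves $E^n$ and $A^n$. Let $\ell=z/\rho$. The identities $\rho q\,\p_\alpha=z_\alpha S+z^\beta\Omega_{\beta\alpha}$ and $|z|^2\p_\alpha=z_\alpha X+X^\beta\Omega_{\beta\alpha}$ give
\begin{equation}\label{frame}
\jq\p_\alpha=\sum cZ,\qquad\p_\alpha=\ell_\alpha\rho^{-1}X+\bar\p_\alpha,\qquad\bar\p_\alpha=\rho^{-1}\sum cZ .
\end{equation}
Consequently
\begin{equation}\label{quasi}
\begin{split}
\p(H\p U)&=W^\beta(H)\p_\beta U+\rho^{-4}\Phi(H)X^\alpha X^\beta\p_\alpha\p_\beta U+\sum c\,\rho^{-1}H\,Z\p U\\
&=\sum c\,(\dd H)\,Z^{\le1}\p U .
\end{split}
\end{equation}
We also have
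\begin{equation}\label{dPhi}
\p_\alpha\Phi(H)=z_\nu\bigl(\Omega_{\mu\alpha}H^{\mu\nu}+z_\alpha W^\nu(H)+2H_\alpha{}^\nu\bigr).
\end{equation}

Let $v=(|x|^2-|y|^2)/|z|^2$. The \emph{wave zone} is the set $\{|z|\ge1,\ |v|\le1/2\}$. It has coordinates $(v,\theta)$, where $\theta\in\R\times\mathbb T^2$ consists of $\log|z|$ and the arguments of $x$ and $y$. There $dz=\frac14|z|^4dv\,d\theta$, the fields $T$ are the $\p_{\theta_i}$, and $\jq\simeq\langle\rho v\rangle$. Outside the wave zone $\jq\simeq\rho$.

In local estimates, a shell on the right hand side is understood to be enlarged by a fixed factor. For $\rho(z)\simeq R$,
\begin{equation}\label{sob}
|f(z)|\lesssim R^{-3/2}\jq^{-1/2}\|Z^{\le3}f\|_{(R)},\qquad
|f(z)|\lesssim R^{-1}\|Z^{\le3}(\p f,f/\rho)\|_{(R)} .
\end{equation}
The first bound is Sobolev's inequality, on a box of size $1$ in $\theta$ and $\jq/R$ in $v$, or on a ball of radius comparable to $R$ outside the wave zone. The second follows by integrating the first bound for $\p f$ across the wave zone. Hence, if $\|h\|_n=\eps$,
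\begin{equation}\label{point}
\begin{gathered}
|Z^{\le m-3}h|\lesssim\eps\rho^{-1/2},\qquad|Z^{\le m-3}\dd h|\lesssim\eps\rho^{-1}\jq^{-1/2},\\
|Z^{\le m+1}(h,\rho W)|\lesssim\eps\rho^{-1/2+\delta},\qquad|Z^{\le m+1}\p h|\lesssim\eps\rho^{-1+\delta}.
\end{gathered}
\end{equation}

Let $L^2_a$ have the norm $\|\rho^af\|$, and let $H^{-1}_a$ have the norm
\[
\inf\bigl\{\|\rho^{a+1}f_0\|+\|\rho^aF\|:\ f=f_0+\p_\alpha F^\alpha\bigr\}.
\]
Up to equivalence, this is the norm dual to $\|\rho^{-a}(\p\varphi,\varphi/\rho)\|$. Symbols act boundedly on $H^{-1}_a$. Sources are measured by
\begin{gather*}
[f]_0=\|f\|_{H^{-1}_{-\delta}}+\|\rho^{-\delta}f\|,\qquad[f]_1=\|\rho^{1/2-\delta}\DD f\|,\\
\|f\|_{Y^n}=[Z^{\le n}f]_0+[Z^{\le n-1}f]_1,
\end{gather*}
and solutions by
\[
\|u\|_{U^n}=\|\rho^{-1-\delta}Z^{\le n}u\|+\|\p u\|_{E^n},\qquad\tn u_n=\|u\|_{U^n}+\|\p u\|_{A^m}.
\]

A \emph{multiplier} will mean a homogeneous Fourier multiplier which is smooth for $\zeta\ne0$. A multiplier of degree $0$ is bounded on $L^2_a$ for $|a|<2$, because $\rho^{2a}$ is an $A_2$ weight (Stein 1993, ch.~V). A multiplier of degree $-1$ has kernel $O(|z-z'|^{-3})$, so it maps $L^2_{a+1}$ to $L^2_a$ for $-2<a<1$, by Schur's test with the function $\rho^{-2}$. In this last range it follows that multipliers of degree $0$ preserve $H^{-1}_a$, and those of degree $-1$ map $H^{-1}_a$ to $L^2_a$. Commuting a multiplier with $Z$ or $D_\sigma$ produces a multiplier of the same degree (composed with $\tau_\sigma$ in the second case), with uniform bounds. So these statements persist with derivatives, and multipliers of degree $0$ preserve $Y^n$.

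Let $\PP$ be the multiplier which projects symmetric tensors onto $\{\zeta_\mu\hat h^{\mu\nu}=0\}$, orthogonally for the Euclidean inner product. Contraction with $\zeta\neq0$ maps symmetric tensors onto vectors, so
\[
1-\PP=K\dv
\]
for a multiplier $K$ of degree $-1$.

\subsection{The coercive estimate}

Write $P=\Box+\p(H\p\,\cdot\,)$. Choose $c_\alpha>0$ so that
$\sum_{|\alpha|=j}c_\alpha|\p^\alpha w|^2=\sum_{i+l=j}|\nabla_x^i\nabla_y^lw|^2$,
with full tensor norms on the right.

\begin{lemma}\label{coercive}
Let $j\ge0$, and suppose that $b\ge0$ and $\eps=\sup(|H|+\rho|\p H|)$ are small, depending on $j$. Let $\dv w=0$ and $k=\PP Xw$. Assume that $w\in H^{j+2}_{\rm loc}$, that $(\p,\rho^{-1})\p^{\le j}w\in L^2_{-b}$, and that $P\p^\alpha k\in H^{-1}_{-b}$ for $|\alpha|=j$. Then
\begin{gather}
\|\rho^{-b}\nabla^{j+1}w\|^2\lesssim-\sum_{|\alpha|=j}c_\alpha\langle P\p^\alpha k,\rho^{-2b}\p^\alpha w\rangle,\label{co1}\\
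\|\rho^{-1-b}\nabla^jk\|\lesssim\|\rho^{-b}\nabla^{j+1}w\|\lesssim\sum_{|\alpha|=j}\|P\p^\alpha k\|_{H^{-1}_{-b}}.\label{co2}
\end{gather}
\end{lemma}

\begin{proof}
Since $(\dv Xw)^\nu=(\p_\mu X^\lambda)\p_\lambda w^{\mu\nu}$, we have $k=Xw+Mw$, where $M$ is a multiplier of degree $0$ and $\PP Mw=0$. Let $V=\p^\alpha w$, where $\p^\alpha$ has $i$ derivatives in $x$ and $l$ in $y$. Then
\[
\p^\alpha k=(X+i-l)V+MV .
\]
Hardy's inequality $\|\rho^{-1-b}V\|\lesssim\|\rho^{-b}\p V\|$ gives the first bound in \eqref{co2}. The second follows from \eqref{co1}, which we now prove.

Let $\chi=\rho^{-2b}$ and $\mathfrak g=\eta+H$. Write $\approx$ for equality up to $O(b+\eps)\|\rho^{-b}\p V\|^2$. Two integrations by parts give
\[
-\langle PXV,\chi V\rangle=\int\chi\,\mathfrak g^{\mu\nu}\p_\mu(XV)\,\p_\nu V-\int XV\,\p_\mu(\mathfrak g^{\mu\nu}\p_\nu\chi\,V),
\]
and the last integral is $\approx0$. Since $\dv X=0$, the first integral equals
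\[
\int\chi\,\mathfrak g^{\mu\nu}(\p_\mu X^\lambda)\p_\lambda V\p_\nu V-\frac12\int X(\chi\mathfrak g^{\mu\nu})\p_\mu V\p_\nu V\approx\int\chi|\p V|^2,
\]
because $\eta^{\mu\nu}\p_\mu X^\lambda=\delta^{\nu\lambda}$. In the same way
\[
-\langle PV,\chi V\rangle\approx\int\chi\,(|\nabla_xV|^2-|\nabla_yV|^2),\qquad
-\langle PMV,\chi V\rangle\approx\langle M\p^\mu V,\chi\p_\mu V\rangle .
\]
In the last pairing we may replace $\chi\p_\mu V$ by $(1-\PP)(\chi\p_\mu V)=K(\p\chi\cdot\p_\mu V)$. This has norm $O(b)\|\rho^{-b}\p V\|$ in $L^2_b$, so the pairing is $\approx0$. To justify these steps, first cut off $\chi$ at radius $R$. The extra terms are bounded by $\|\rho^{-b}(\p V,V/\rho,M\p V)\|_{(R)}^2$, which tends to zero.

Up to errors of the same size, the right side of \eqref{co1} is therefore
\[
\int\chi\sum_{i+l=j}\Bigl((1+i-l)|\nabla_x^{i+1}\nabla_y^lw|^2+(1-i+l)|\nabla_x^i\nabla_y^{l+1}w|^2\Bigr).
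\]
The mixed terms cancel in pairs, leaving $(j+1)\int\chi\,(|\nabla_x^{j+1}w|^2+|\nabla_y^{j+1}w|^2)$. Every derivative of order $j+1$ is obtained from these pure ones by a multiplier of degree $0$. The errors can thus be absorbed.
\end{proof}

\subsection{Boosts and radiation}

The boosts do not commute with $X$, but the equation controls them. Put $\|f\|_*=\|\rho^{-1-\delta}\p^{\le1}f\|$.

\begin{lemma}\label{boost}
If $f\in H^2_{\rm loc}$, then $\|Bf\|_*\lesssim\|T^{\le1}f\|_*+[\Box f]_0$.
\end{lemma}

\begin{proof}
Expanding the squares gives $\sum_B(Bf)^2=\sum_T(Tf)^2-\rho q\,\p^\alpha f\p_\alpha f$. Let $\chi$ be a cutoff at a large radius, and let $\psi=\chi^2\rho^{-1-2\delta}q$. Multiplying by $\chi^2\rho^{-2-2\delta}$ and integrating, we get
\[
\sum_B\|\chi\rho^{-1-\delta}Bf\|^2=\sum_T\|\chi\rho^{-1-\delta}Tf\|^2+\langle\Box f,\psi f\rangle-\frac12\int(\Box\psi)f^2 .
\]
Here $|\Box\psi|\lesssim\rho^{-2-2\delta}$. Since $|q\p f|\lesssim\sum|Bf|+\sum|Tf|$, the pairing is at most
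\[
C\|\Box f\|_{H^{-1}_{-\delta}}\Bigl(\sum_B\|\chi\rho^{-1-\delta}Bf\|+\|\rho^{-1-\delta}T^{\le1}f\|\Bigr).
\]
Absorb the terms with $B$ and remove the cutoff. Then repeat the argument for $\p f$.
\end{proof}

The next estimate captures the radiation. It requires no condition at infinity.

\begin{lemma}\label{energy}
Let $V\in H^2_{\rm loc}$ be vector valued.

\emph{(a)} Suppose that $|H|+\rho|\p H|\le\eps$ and $|PV|\le\eps\rho^{-1}|\p V|+F$, with $\eps$ small depending on $\delta$. Then
\[
\|\rho^{-1/2-\delta}\p V\|\lesssim\|\rho^{1/2-\delta}F\|+\|\rho^{-3/2-\delta}T^{\le1}V\|+\|\rho^{-2}\p V\|.
\]

\emph{(b)} For each $R$,
\[
R^{-1/2}\|\p V\|_{(R)}\lesssim\sum_{R'\le4R}R'^{1/2}\|\Box V\|_{(R')}+\|\rho^{-3/2}T^{\le1}V\|+\|\rho^{-2}\p V\|.
\]
\end{lemma}

\begin{proof}
Let $r=|z|$ and $\mathcal T=(SV)^2+2(\Omega_xV)^2+2(\Omega_yV)^2$. Expanding the squares gives
\[
(XV)^2-\rho q\,\p^\alpha V\p_\alpha V=r^2|\p V|^2-\mathcal T .
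\]
For a smooth compactly supported radial function $a(r)$, set $\omega=ra$ and $\psi=-\rho q\,a'/(2r)$. Integration by parts and the last identity yield
\begin{equation}\label{mor}
-\int\Box V\,(aXV+\psi V)=\int\Bigl(\omega'|\p V|^2-\frac{a'}r\,\mathcal T-\frac12(\Box\psi)V^2\Bigr).
\end{equation}
Take $\chi$ smooth and nonincreasing, equal to $1$ on $[0,\frac12]$, positive exactly on $[0,4)$, and with $\chi\lesssim-\chi'$ on $[1,4]$.

For (a) let $\omega=r^{-2\delta}\chi(\rho/R)$ when $r\ge1$, so that $-\omega'\ge2\delta\omega/r$ there. The region $r\le1$ is covered by the last two terms of the estimate. After the same integrations by parts, $\p(H\p V)$ contributes at most
\[
C\eps\int(\omega/r+|\omega'|)|\p V|^2+C\int\rho^{-3-2\delta}V^2 ,
\]
and so does the term $\eps\rho^{-1}|\p V|$. The first integral is absorbed by $\int|\omega'||\p V|^2$. Apply the Cauchy--Schwarz inequality to the terms with $F$, and let $R\to\infty$.

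For (b) let $\omega=\chi(\rho/R)$ when $r\ge1$, and put $e_R^2=R^{-1}\int_{\rho\ge R}\chi(\rho/R)|\p V|^2$. If $M_R$ is the right side of (b), then \eqref{mor} gives $e_R^2\lesssim M_R^2+M_R\max_{R'\le R}e_{R'}$. Since $M_R$ increases with $R$, we obtain $e_R\lesssim M_R$.
\end{proof}

\section{The nonlinear terms near the light cone}

\subsection{Products}

The half derivative in $\DD$ is dictated by the following lemma. It is the regularity that the first estimate needs, and also the regularity that the second supplies.

\begin{lemma}\label{product}
We have
\begin{gather}
[f\,Z^{\le1}g]_0+[fg]_1\lesssim\|f\|_{A^4}\|g\|_{E^1},\label{prod}\\
\|\rho^{-1/2}\DD(\varphi/\jq)\|\lesssim\|(\p\varphi,\varphi/\rho)\|.\label{trace}
\end{gather}
\end{lemma}

\begin{proof}
Let $\|f\|_{A^4}=1$. By \eqref{sob}, $|Z^{\le1}f|\lesssim\rho^{-1}\jq^{-1/2}$. With the Leibniz rule this bounds every part of \eqref{prod} except the $H^{-1}_{-\delta}$ norm. For that norm we use duality and a partition of unity made of symbols. It suffices to show that, for $\varphi$ supported where $\rho\simeq R$ and with $\|(\p\varphi,\varphi/\rho)\|\le1$,
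\begin{equation}\label{dual}
\Bigl|\int f\,(Z^{\le1}g)\,\varphi\,dz\Bigr|\lesssim R^{-1/2}\|\DD g\|_{(R)} .
\end{equation}
If $\jq\simeq\rho$ on the support of $\varphi$, then $\|Z^{\le1}(f\varphi)\|\lesssim R^{-1/2}$, and \eqref{dual} follows by integration by parts.

Suppose then that $\varphi$ is supported in the wave zone, and use the measure $dv\,d\theta$. The trace theorem for $H^1$, the Sobolev inequality in $\theta$, and the definition of $\DD$ give respectively
\[
\|\varphi\|_{L^\infty_vH^{1/2}_\theta}\lesssim R^{-1},\qquad
\|Z^{\le1}f\|_{L^2_vL^\infty_\theta}\lesssim R^{-3/2},\qquad
\|g\|_{L^2_vH^{1/2}_\theta}\lesssim R^{-2}\|\DD g\|_{(R)} .
\]
In particular $\|\varphi\,Z^{\le1}f\|\lesssim R^{-1/2}$, which settles the term in which $g$ is not differentiated. Now write $Z=\sum c_i\p_{\theta_i}+Z'$. Here the $c_i$ are smooth functions of $v$ and the two angles, and $Z'$ is a translation or such a function times $v\p_v$. The field $Z'$ has length $O(\jq)$ and bounded divergence. Thus $\|Z'(f\varphi)\|\lesssim R^{-1/2}$, and we can again integrate by parts. The remaining terms are at most
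\[
CR^4\int\|g\|_{H^{1/2}_\theta}\|f\|_{C^1_\theta}\|\varphi\|_{H^{1/2}_\theta}\,dv\lesssim R^{4-2-3/2-1}\|\DD g\|_{(R)} .
\]
This proves \eqref{dual}.

For \eqref{trace}, localize and normalize $\varphi$ in the same way. Where $\jq\simeq\rho$, use $\|\DD(\varphi/\jq)\|\lesssim R^{-1}\|Z^{\le1}\varphi\|\lesssim1$. In the wave zone the left side of \eqref{trace} is at most a constant times
\[
\|\p\varphi\|+R^{3/2}\|\langle Rv\rangle^{-1}\|_{L^2_v}\|\varphi\|_{L^\infty_vH^{1/2}_\theta}\lesssim1.\qedhere
\]
\end{proof}

Since $N/2+4\le m-1$, the Leibniz rule and \eqref{prod} give, for $n\le N$,
\begin{equation}\label{tame}
\|fg\|_{Y^1}\lesssim\|f\|_{A^5}\|g\|_{E^1},\qquad
\|fg\|_{Y^n}\lesssim\|f\|_{A^{m-1}}\|g\|_{E^n}+\|f\|_{E^n}\|g\|_{A^{m-1}} .
\end{equation}

\subsection{The weak null structure}

A source of critical decay will be admitted only in the direction $\ell\otimes\ell$. Define
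\[
\|f\|_{\mathcal S^n}=\inf_{f=\phi\,\ell\otimes\ell+f'}\Bigl(\|\phi\|_{Y^n}+\|\rho\phi\|_{A^m}+\|f'\|_{Y^n}+\|\rho^{(1+\kappa)/2}Z^{\le m}f'\|\Bigr).
\]
For tensors $h$ and $p$ put
\[
\mathcal N(h,p)=\p(h\p p)+h*\p W(h)+Q(h)(\p h,\p h),
\]
so that $\mathcal G(h)=Lh+\mathcal N(h,h)$ by \eqref{einstein}.

\begin{lemma}\label{null}
Let $n\in\{N-1,N\}$ and let $\|h\|_n$ be small. Then
\begin{gather}
\|\mathcal N(h,p)\|_{\mathcal S^n}\lesssim\|h\|_n\bigl(\|h\|_n+\|\p p\|_{E^{n+1}}+\|\p p\|_{A^m}\bigr),\label{N1}\\
\|\rho^{(1+\kappa)/2}Z^{\le m}\p(h\p p)\|\lesssim\|h\|_n\|\p p\|_{E^n}.\label{N2}
\end{gather}
If the $A^m$ norms of $\dd h,\dd h',\p p,\p p'$ are at most a small $\eps$, then
\begin{equation}\label{N3}
\|\mathcal N(h,p)-\mathcal N(h',p')\|_{Y^1}\lesssim\eps\bigl(\|\dd(h-h')\|_{E^1}+\|\p(p-p')\|_{E^2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{quasi}, and since $h*\p W=(h/\rho)*(\rho\p W)$, the quadratic part of $\mathcal N$ is a sum of terms $c\,\dd h\,Z^{\le1}\p p$ and $c\,\dd h\,\dd h$. Their $Y^n$ and $Y^1$ bounds follow from \eqref{tame}. The terms of higher degree are treated in the same way by \eqref{prod}. If the highest derivative, or the difference, falls on the argument of $Q$, we write that argument as $\rho\,(h/\rho)$ and absorb the factor $\rho$ into one factor $\p h$ by \eqref{point}. This proves \eqref{N3} and the $Y^n$ bound for $\mathcal N$.

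Let $\dot h=\rho^{-1}Xh$. By \eqref{frame},
\[
\p_\alpha h=\ell_\alpha\dot h+\bar\p_\alpha h,\qquad
\ell_\mu\dot h^{\mu\nu}=W^\nu-\bar\p_\mu h^{\mu\nu},\qquad
\ell_\alpha\ell^\alpha\dot h=\rho^{-1}\sum cZh .
\]
Each term of $Q(0)(\ell\otimes\dot h,\ell\otimes\dot h)$ contains two factors $\ell$. Either they carry the two free indices, or one of them is contracted with $\ell$ or with $\dot h$. Hence $\mathcal N=\phi\,\ell\otimes\ell+f'$, where $\phi=\dot h*\dot h$ and each term of $f'$ is a coefficient times two factors. The first factor is one of
\[
W,\qquad\rho^{-1}Z^{\le1}h,\qquad\frac{\Phi(h)}{\rho^2\jq},\qquad(Q(h)-Q(0))\p h .
\]
By \eqref{point} and the definition of the norm, it is $O(\|h\|_n\rho^{-1-\kappa})$ together with $m$ derivatives $Z$. The second factor is $\dd h$ or $Z^{\le1}\p p$, and it lies in $L^2_{-1/2-\delta}$ together with $m$ derivatives. Since $\delta\le\kappa/2$, this gives \eqref{N2} and the weighted bound for $f'$. Finally $\|\phi\|_{Y^n}+\|\rho\phi\|_{A^m}\lesssim\|h\|_n^2$ by \eqref{tame} and \eqref{point}.
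\end{proof}

\subsection{Straightening the cone}

The correction $u$ to a linearized solution will satisfy the gauge condition
\begin{equation}\label{gauge}
\dv(\rho^\gamma u)=0,\qquad\text{that is,}\qquad W^\nu(u)=-\gamma\rho^{-1}(\p_\mu\rho)\,u^{\mu\nu}.
\end{equation}
It may have a tail of size $1/\rho$, and then $\Phi(u)$ is too large for the norm $\|\cdot\|_n$. We repair this by a linearized change of coordinates. It plays the role of the tortoise coordinate of the Schwarzschild metric.

\begin{lemma}\label{straight}
There is a linear map $u\mapsto s(u)$, defined for $u\in U^1$ satisfying \eqref{gauge}, such that $Ls(u)=0$ and
\begin{align}
\|\dd(u+s(u))\|_{E^n}+\|\p s(u)\|_{E^{n+1}}&\lesssim\|u\|_{U^n}&&(1\le n\le N),\label{s1}\\
\|u+s(u)\|_n+\|\p s(u)\|_{A^m}&\lesssim\tn u_n&&(n=N-1,\ N).\label{s2}
\end{align}
\end{lemma}

\begin{proof}
Let $\|u\|_{U^n}=1$ and $\Phi=\Phi(u)$. By \eqref{dPhi} and \eqref{gauge},
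\begin{equation}\label{PhiH1}
\|\rho^{-3-\delta}Z^{\le n}\Phi\|+\|\rho^{-2-\delta}\p Z^{\le n-1}\Phi\|\lesssim1 .
\end{equation}
Let $\chi_R$ be a dyadic partition of unity, let $J_R$ be a mollifier of radius $R^{7/8}$, and fix a large $R_0$. Put
\[
\tilde\Phi=\sum_{R\ge R_0}\chi_R\,J_R\Phi .
\]
The iterated commutators of the fields $Z$ with $J_R$ are convolutions with kernels of the same size and scale as that of $J_R$, and of mean zero. Hence $\tilde\Phi$ also satisfies \eqref{PhiH1}, and
\begin{equation}\label{smooth}
\|\rho^{-3-\delta+7j/8}\p^jZ^{\le n}\tilde\Phi\|\lesssim1\qquad(0\le j\le3).
\end{equation}
Define
\[
\beta(z)=-\frac12\int_0^1\tilde\Phi(tz)\,\frac{dt}{t^2},\qquad
\xi^\mu=\frac{\beta X^\mu}{|z|^2},\qquad
s(u)^{\mu\nu}=\p^\mu\xi^\nu+\p^\nu\xi^\mu-\eta^{\mu\nu}\p_\alpha\xi^\alpha .
\]
Then $W(s)=\Box\xi$, and so $Ls=0$. Also $z_\mu\xi^\mu=\beta$ and $2(S-1)\beta=-\tilde\Phi$, whence
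\begin{equation}\label{Phis}
\Phi(u+s)=\Phi-\tilde\Phi-\rho q\,\p_\alpha\xi^\alpha .
\end{equation}
By Minkowski's inequality and scaling, $\beta$ satisfies \eqref{smooth} with the extra factor $\int_0^1t^{-1+\delta+j/8}dt$. Therefore
\begin{equation}\label{xi}
\|\rho^{-1/2}Z^{\le n}(\rho^{j-2}\p^j\xi)\|\lesssim1\qquad(0\le j\le3).
\end{equation}
This bounds $\p s$, $s/\rho$, $\rho\p^2s$ and the contribution of the last term of \eqref{Phis} in all the required $E$ and $A$ norms. The quantities $\p u$, $u/\rho$ and $\rho\p W(u)$ are bounded directly, using \eqref{gauge}. For $(\Phi-\tilde\Phi)/(\rho^2\jq)$ use \eqref{PhiH1}, and apply \eqref{trace} to $\varphi=\rho^{-2-\delta}Z^{\le n-1}(\Phi-\tilde\Phi)$. This proves \eqref{s1}.

For \eqref{s2} it remains to prove the pointwise bound on $\Phi(u+s)$, which implies the $A^m$ bound for that component of $\dd(u+s)$. By \eqref{sob} and \eqref{xi} we have $|Z^{\le m}\p\xi|\lesssim\rho^{-1/2}$. So the last term of \eqref{Phis} is $O(\rho^{1/2}\jq)$, together with $m$ derivatives. By \eqref{sob} and \eqref{PhiH1}, $|\p Z^{\le m}\Phi|\lesssim\rho^{1/2+\delta}\jq^{-1/2}$. The integral of $\jq^{-1/2}$ over a ball of radius $r\le\rho/2$ is $O(r^{7/2})$. Thus for large $\rho$
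\[
|Z^{\le m}(\Phi-\tilde\Phi)(z)|\lesssim\int_{|z'-z|\lesssim\rho^{7/8}}\frac{|\p Z^{\le m}\Phi(z')|}{|z-z'|^3}\,dz'\lesssim\rho^{15/16+\delta}\le\rho^{1-\kappa}.
\]
For bounded $\rho$ the Sobolev inequality suffices.
\end{proof}

\section{The linear problem}

\begin{definition}
The class $\mathcal C^n$ consists of the tensors $u=\rho^{-\gamma}\PP Xw$ such that $\|u\|_{U^n}<\infty$, $\dv w=0$, and
\begin{equation}\label{wnorm}
(\p,\rho^{-1})\p^\alpha T^Jw\in L^2_{-\delta-\gamma}\qquad\text{for }|\alpha|+|J|\le n+2 .
\end{equation}
We write $\mathcal C=\mathcal C^1$. Every such $u$ satisfies \eqref{gauge}.
\end{definition}

Membership of $\mathcal C$ is the nonlocal condition which takes the place of zero Cauchy data. We now solve in this class the equation
\begin{equation}\label{lin}
Lu+\PP\,\p(H\p u)=\PP f .
\end{equation}

\begin{theorem}\label{linear}
Let $\eps=\|H\|_N$ be small, depending on $N,\delta,\gamma$.

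\emph{(a)} If $u\in\mathcal C$ solves \eqref{lin}, then $\|u\|_{U^1}\lesssim\|f\|_{Y^1}$.

\emph{(b)} If $n\in\{N-1,N\}$ and $f\in\mathcal S^n$, then \eqref{lin} has a solution $u\in\mathcal C$ with $\tn u_n\lesssim\|f\|_{\mathcal S^n}$. The norms \eqref{wnorm} with $|\alpha|+|J|\le3$ obey the same bound.
\end{theorem}

The proof rests on two a priori estimates. Their implied constants may depend on $N$ and $\delta$, but not on $\gamma$.

\begin{lemma}\label{high}
Let $n\in\{1,N-1,N\}$, and let $u\in\mathcal C^n$ solve \eqref{lin}. Then
\[
\|u\|_{U^n}+\sum_{|J|\le n,\ |\alpha|+|J|\le n+1}\|\rho^{-\delta-\gamma}\p\p^\alpha T^Jw\|\lesssim\|f\|_{Y^n}+\eps\|\p u\|_{A^m}.
\]
For $n=1$ the last term may be omitted.
\end{lemma}

\begin{lemma}\label{low}
Let $u\in U^{N-1}$ satisfy \eqref{gauge}, and suppose that $Lu=\phi\,\ell\otimes\ell+F$. Then
\[
\|\p u\|_{A^m}\lesssim\gamma^{-1}\|\rho\phi\|_{A^m}+\|\rho^{(1+\kappa)/2}Z^{\le m}F\|+\|u\|_{U^{N-1}} .
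\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{high}]
Put
\[
\mathcal R=\|f\|_{Y^n}+(\gamma+\eps)\|u\|_{U^n}+\eps\|\p u\|_{A^m}.
\]
When $n=1$ the last term is omitted, and in every product below the factor coming from $H$ is placed in the $A$ norm. It suffices to bound the left side of the lemma by $C\mathcal R$.

\emph{The commuted equation.} Equation \eqref{lin} says that
\[
Pu=\PP f+(\Box-L)u+K\p_\alpha\bigl(\p_\mu H^{\alpha\beta}\p_\beta u^{\mu\,\cdot}+H^{\alpha\beta}\p_\beta W(u)\bigr),
\]
the last term being $(1-\PP)\p(H\p u)$. By \eqref{gauge}, the second term has $Y^n$ norm $O(\gamma)\|u\|_{U^n}$. Since $K\p_\alpha$ has degree $0$, \eqref{tame} gives $\|Pu\|_{Y^n}\lesssim\mathcal R$.

Next, $PZ^Iu$ is a linear combination of $Z^{\le|I|}Pu$ and of terms
\[
\p\bigl((\mathcal L_Z^{I'}H)\,\p Z^{I''}u\bigr),\qquad|I'|+|I''|\le|I|,\quad|I''|<|I|,
\]
where $\mathcal L$ is the Lie derivative. Now $\Phi(\mathcal L_ZH)-Z\Phi(H)$ is a constant multiple of $\Phi(H)$, or has the form $z*H$ if $Z$ is a translation. By \eqref{quasi}, each of these terms is therefore a sum of products $c\,Z^{\le|I'|}\dd H\cdot Z^{\le|I''|+1}\p u$. Both factors have order at most $|I|$, and one of them has order at most $m-4$. So \eqref{prod} yields
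\begin{equation}\label{PZ}
[PZ^{\le n}u]_0+[PZ^{\le n-1}u]_1\lesssim\mathcal R .
\end{equation}
Since $P\p_\mu V=\p_\mu PV-\p((\p_\mu H)\p V)$, we also have $\|P\p Z^{\le n}u\|_{H^{-1}_{-\delta}}\lesssim\mathcal R$.

\emph{Derivatives without boosts.} Let $k=\rho^\gamma u$. The operators $\mathcal L_T$ differ from $T$ by constant matrices. They commute with $X$ and $\PP$, and they preserve the condition $\dv w=0$. Hence Lemma \ref{coercive}, with $b=\delta+\gamma$, applies to $\mathcal L_T^Jw$ and $\mathcal L_T^Jk$. For $|J|\le n$ and $|\alpha|+|J|\le n+1$, the tensor $\p^\alpha\mathcal L_T^Jk$ is a sum of terms $\rho^\gamma cV$. Here $V$ is among $\p^{\le1}Z^{\le n}u$, and $c$ is either a constant or $\gamma$ times a symbol. In both cases
\[
\|[P,\rho^\gamma c]V\|_{H^{-1}_{-\delta-\gamma}}\lesssim\gamma\|\rho^{-1-\delta}V\| .
\]
Thus \eqref{co2} bounds the stated norms of $w$, and also $\|\rho^{-1-\delta}\p^\alpha T^Ju\|$, by $C\mathcal R$.

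\emph{Boosts.} By \eqref{PZ}, \eqref{quasi} and \eqref{prod}, $[\Box Z^{\le n-1}u]_0\lesssim\mathcal R$. The fields in a string $Z^I$ can be reordered modulo shorter strings. Lemma \ref{boost}, with induction on the length and then on the number of boosts, gives
\begin{equation}\label{star}
\|Z^{\le n}u\|_*\lesssim\mathcal R .
\end{equation}

\emph{Radiation.} It remains to bound $\|\rho^{-1/2-\delta}\DD\p V\|$ for $V$ among $Z^{\le n-1}u$. Apply Lemma \ref{energy}(a) to $V$, to $\p V$ and to $D_\sigma V$, and take the $L^2$ norm in $\sigma$. The commutator $[\p,D_\sigma]V$ is bounded by $C|\p V|\circ\tau_\sigma$, so it is controlled by the estimate for $V$. For any $F$,
\[
\|D_\sigma F\|_{(R)}\lesssim\min(\sigma^{-1},R)\,\|\p^{\le1}F\|_{(R)},\qquad\int_0^1\min(\sigma^{-2},R^2)\,d\sigma\le2R .
\]
The last two terms in Lemma \ref{energy}(a) are therefore bounded by $C\|Z^{\le1}V\|_*$, and \eqref{star} controls them.

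We turn to the sources. We have $|P\p V-\p PV|\lesssim\eps\rho^{-1}|\p^{\le1}\p V|$. With $\lambda=e^{2\sigma}$ for $T=S$ and $\lambda=1$ otherwise,
\[
PD_\sigma V=\frac{\lambda\,(PV)\circ\tau_\sigma-PV}\sigma+\p\bigl(H_\sigma\p(V\circ\tau_\sigma)\bigr),\qquad H_\sigma=\frac{H-\lambda\tau_\sigma^*H}\sigma .
\]
The first term is controlled by $[PV]_1$. Uniformly in $\sigma$,
\[
|H_\sigma|\lesssim\eps\rho^{-1/2},\qquad|\p H_\sigma|\lesssim\eps\rho^{-1},\qquad|\Phi(H_\sigma)|\lesssim\eps(\rho+\rho^{1/2}|q|).
\]
By the first line of \eqref{quasi}, the second term is thus at most
\[
C\eps\bigl(\rho^{-1}|\p^{\le1}\p V|+\rho^{-3/2}|Z\p V|\bigr)\circ\tau_\sigma .
\]
Its norm in $L^2_{1/2-\delta}$ is $O(\eps)\|\p V\|_{E^1}\lesssim\mathcal R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{low}]
Let $e,e'$ range over the covectors $\rho^{-1}(z^\mu dz^\nu-z^\nu dz^\mu)$. They annihilate $\ell$. Together with $d\rho$ they span all covectors, uniformly for $|z|\ge1$. Put
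\[
u_0=u(e,e'),\qquad u_1=u(e,d\rho),\qquad u_2=u(d\rho,d\rho),
\]
and define $(Lu)_j$ in the same way. The term $\phi\,\ell\otimes\ell$ contributes only to $(Lu)_2$.

Write $\equiv$ for equality modulo $\sum c\rho^{-2}Z^{\le1}u$. If $c$ is a product of components of these covectors, then $c$ is a symbol with $Sc=O(\rho^{-2})$. By \eqref{frame} it follows that $\Box(cu)\equiv c\,\Box u$. By \eqref{frame} and \eqref{gauge} we have $e_\mu\p^\mu W=e_\mu\bar\p^\mu W\equiv0$. Using \eqref{gauge} twice gives $\p_\alpha W^\alpha\equiv0$. The formula for $L$ now shows that
\[
\Box u_j+j\gamma\rho^{-1}\p^\mu\rho\,\p_\mu u_j\equiv(Lu)_j,\qquad\text{that is,}\qquad
\rho^{-j\gamma/2}\,\Box(\rho^{j\gamma/2}u_j)\equiv(Lu)_j .
\]

Apply Lemma \ref{energy}(b) to $V=Z^{\le m}(\rho^{j\gamma/2}u_j)$. Its last two terms are $O(\|u\|_{U^{N-1}})$. The terms suppressed by $\equiv$ contribute at most $C\sum R'^{-1/2+\delta+\gamma}\|u\|_{U^{N-1}}$. The contribution of $F$ is summable because $\gamma\le\kappa/4$. For $j=2$ there is also the contribution
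\[
C\sum_{R'\le4R}R'^{\gamma}\|\rho\phi\|_{A^m}\lesssim\gamma^{-1}R^\gamma\|\rho\phi\|_{A^m}.
\]
Dividing by $R^{j\gamma/2}$ bounds each $\p u_j$ in $A^m$. The terms in which $\p$ falls on a weight or a covector are bounded by $\|u/\rho\|_{A^m}\lesssim\|u\|_{U^{N-1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Part (a) is Lemma \ref{high} with $n=1$. For (b) we first suppose that $H$ and $f$ are in $C_0^\infty$.

\emph{Existence.} Let $b=\gamma/2$, $k=\PP Xw$, $u=\rho^{-\gamma}k$, and $\mathcal Aw=Lu+\p(H\p u)$. For $|\alpha|=j\le2N$, the Leibniz rule, \eqref{gauge} and the first bound in \eqref{co2} give
\[
\|\p^\alpha\mathcal Aw-\rho^{-2b}P\p^\alpha k\|_{H^{-1}_b}\le C(\gamma+\eps)\|\rho^{-b}\nabla^{j+1}w\|+C_H\sum_{i<j}\|\rho^{-b}\nabla^{i+1}w\|,
\]
where $C_H$ depends on higher derivatives of $H$. Add the inequalities \eqref{co1} with weights $1=d_0\gg d_1\gg\dots\gg d_{2N}>0$ depending on $C_H$. We obtain
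\begin{equation}\label{lions}
\sum_{j\le2N}d_j\|\rho^{-b}\nabla^{j+1}w\|^2\lesssim-\sum_{|\alpha|\le2N}d_{|\alpha|}c_\alpha\langle\p^\alpha\mathcal Aw,\p^\alpha w\rangle .
\end{equation}
Let $\mathcal D$ be the space of real divergence free tensors with Fourier transform in $C_0^\infty(\R^4\setminus0)$. Let $\mathcal V$ be its completion in the norm on the left of \eqref{lions}. On $\mathcal D$ the right side is $-\langle\mathcal Aw,\Lambda w\rangle$, where $\Lambda$ is a scalar constant coefficient operator with symbol at least $1$. In particular $\Lambda\mathcal D=\mathcal D$.

We use the following form of the Lax--Milgram theorem (Lions 1961, ch.~III). Suppose that a bilinear form $\mathcal B$ on $\mathcal V\times\mathcal D$ is continuous in its first argument, and that $\mathcal B(\varphi,\varphi)\gtrsim\|\varphi\|_{\mathcal V}^2$ on $\mathcal D$. Then every continuous functional on $\mathcal V$ agrees on $\mathcal D$ with $\mathcal B(w,\cdot)$ for some $w\in\mathcal V$. Taking $\mathcal B(w,\varphi)=-\langle\mathcal Aw,\Lambda\varphi\rangle$ and the functional $-\langle\Lambda f,\cdot\rangle$, we find $w\in\mathcal V$ with $\mathcal Aw-f$ orthogonal to $\mathcal D$. Then $\PP(\mathcal Aw-f)$ is a polynomial in $L^2_{-1}$, so it vanishes. Since $\PP Lu=Lu$, this is \eqref{lin}.

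\emph{Regularity.} We have $Lu=F:=\PP(f-\p(H\p u))$. The argument of $\PP$ is compactly supported and lies in $H^{2N-2}$. Hence $Z^{\le2N-2}F\in L^2_a\cap H^{-1}_a$ for all $a<1$.

Pull-back by $\tau_\sigma$ commutes with $X$ and $\PP$, and with $L$ up to a constant factor. It multiplies $\rho^{-\gamma}$ by $1+\sigma c$, where $c$ is a symbol uniformly in $\sigma$. So \eqref{lions}, with $H=0$ and fewer derivatives, bounds the difference quotients of $w$ along each $T$. Repeating this step, at the cost of one ordinary derivative each time, gives \eqref{wnorm} for $|\alpha|+|J|\le N+2$.

By \eqref{gauge},
\[
\Box u=F+\gamma\sum(c\rho^{-1}\p u+c\rho^{-2}u)
\]
with symbols $c$. Induction with Lemma \ref{boost} gives $\|Z^{\le N+1}u\|_*<\infty$. Lemma \ref{energy}(a), applied with $H=0$ to the vector $Z^{\le N}u$, then gives $\p Z^{\le N}u\in L^2_{-1/2-\delta}$. Thus $u\in\mathcal C^N$.

\emph{The uniform bound.} If $f=\phi\,\ell\otimes\ell+f'$, then
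\[
Lu=\phi\,\ell\otimes\ell-K\dv(\phi\,\ell\otimes\ell)+\PP\bigl(f'-\p(H\p u)\bigr).
\]
Here $\dv(\phi\,\ell\otimes\ell)=z\,(S+5)(\rho^{-2}\phi)$, which is $\rho^{-1}$ times a symbol combination of $S^{\le1}\phi$. Together with $m$ derivatives, it is therefore bounded in $H^{-1}_{(1+\kappa)/2}$ by $C\|\phi\|_{Y^n}$. Lemma \ref{low} and \eqref{N2} give
\[
\|\p u\|_{A^m}\lesssim\gamma^{-1}\|f\|_{\mathcal S^n}+\|u\|_{U^n}.
\]
Combined with Lemma \ref{high}, this proves the bounds in (b), with constants independent of $C_H$.

\emph{The general case.} Cut off $H$, $\phi$ and $f'$ at a large radius. This increases their norms by at most a fixed factor. On a fixed ball these norms are equivalent to ordinary Sobolev norms of $H$, $W(H)$, $\phi$ and $f'$, so we may then mollify. The resulting $u$ and $w$ are uniformly bounded, and $\p(H\p u)$ is bounded in $L^2_{-\delta}$. A weak limit solves \eqref{lin} and satisfies the same bounds.
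\end{proof}

\section{Existence and uniqueness for the Einstein equations}

\begin{definition}
Let $h$ be a symmetric tensor field for which $Lu=Lh$ has a solution $u\in\mathcal C$. Its data are
\[
\Pi h=h-u-s(u).
\]
\end{definition}

By Theorem \ref{linear}(a) with $H=0$, the tensor $u$ is unique. Thus $\Pi$ is linear, $L\Pi h=0$, and $\Pi h=h$ whenever $Lh=0$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\eps=\|h_0\|_{N+1}$. For $u\in\mathcal C$ with $\tn u_N\le\eps$, put
\[
p=h_0+s(u),\qquad h=p+u .
\]
By Lemma \ref{straight}, $Lp=0$ and $\|h\|_N+\|\p p\|_{E^{N+1}}+\|\p p\|_{A^m}\lesssim\eps$. Let $\tilde u\in\mathcal C$ solve
\begin{equation}\label{iter}
L\tilde u+\PP\,\p(h\p\tilde u)=-\PP\mathcal N(h,p).
\end{equation}
By Theorem \ref{linear}(b) and \eqref{N1}, $\tn{\tilde u}_N\le C\eps^2\le\eps$.

Consider two equations \eqref{iter}, with the second marked by primes. For later use we allow $h_0'\ne h_0$. The difference $\tilde u-\tilde u'$ solves \eqref{lin} with $H=h$ and
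\[
f=\mathcal N(h',p')-\mathcal N(h,p)-\p\bigl((h-h')\p\tilde u'\bigr).
\]
Theorem \ref{linear}(a), together with \eqref{N3}, \eqref{quasi}, \eqref{tame} and \eqref{s1}, gives
\begin{equation}\label{contract}
\|\tilde u-\tilde u'\|_{U^1}\le C\eps\bigl(\|u-u'\|_{U^1}+\|\dd(h_0-h_0')\|_{E^2}\bigr).
\end{equation}
With $h_0'=h_0$, this shows that the iterates of $u\mapsto\tilde u$, starting from $0$, converge in $U^1$. By the uniform bounds of Theorem \ref{linear}(b), the limit $u$ lies in $\mathcal C$, satisfies $\tn u_N\le C\eps^2$, and solves \eqref{iter} with $\tilde u=u$. Hence $\Pi h=h_0$, and $\|h-h_0\|_N\lesssim\eps^2$ by \eqref{s2}.

It remains to remove the projection. The tensor $\mathcal G=\mathcal G(h)=Lu+\p(h\p u)+\mathcal N(h,p)$ lies in $L^2_{-\delta}$, and we have shown that $\PP\mathcal G=0$. Thus $\mathcal G=K\dv\mathcal G$. The contracted Bianchi identity and \eqref{point} give $|\dv\mathcal G|\lesssim|\p h||\mathcal G|\lesssim\eps\rho^{-1}|\mathcal G|$. Therefore
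\[
\|\rho^{-\delta}\mathcal G\|\lesssim\|\rho^{1-\delta}\dv\mathcal G\|\lesssim\eps\|\rho^{-\delta}\mathcal G\|,
\]
and $\mathcal G=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We have $Lh=-\mathcal N(h,h)$. This tensor is divergence free, and by \eqref{N1} its $\mathcal S^{N-1}$ norm is $O(\|h\|_N^2)$. Theorem \ref{linear}(b) with $H=0$ gives $u\in\mathcal C$ with $Lu=Lh$ and $\tn u_{N-1}\lesssim\|h\|_N^2$. So $h_0=\Pi h$ is defined, and the first estimate follows from \eqref{s2}.

Put $p=h_0+s(u)=h-u$. Then $\mathcal G(h)=0$ implies \eqref{iter} with $\tilde u=u$, and the same is true for $h'$. The only smallness used in deriving \eqref{contract} is that of $\|h\|_N$, $\|h'\|_N$ and the $A^m$ norms of $\p p,\p p',\p\tilde u'$. All of these are $O(\eps_0)$ here. Hence $\|u-u'\|_{U^1}\lesssim\eps_0\|\dd(h_0-h_0')\|_{E^2}$, and \eqref{s1} completes the proof.
\end{proof}

\section{Completeness, and metrics of full holonomy}

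\begin{proof}[Proof of Theorem \ref{thm3}]
We have $h\in H^{N+1}_{\rm loc}\subset C^{N-2}$. The decay estimates follow from \eqref{point} and \eqref{frame}.

Consider a nonconstant maximal geodesic, in either direction. Let $t$ be its Euclidean arclength and $V$ its Euclidean speed with respect to an affine parameter. The Christoffel symbols are $O(\eps/\rho)$, so
\[
\Bigl|\frac{d^2z}{dt^2}\Bigr|+\Bigl|\frac{d\log V}{dt}\Bigr|\le\frac{C\eps}\rho .
\]
If the length were finite, $V$ would be bounded above and below, and the geodesic could be continued. So $t$ is unbounded. Since $\frac{d^2}{dt^2}|z|^2\ge2-C\eps\ge1$, we have $\rho\ge t/2$ for large $t$, and then $V\lesssim t^{1/2}$. The affine length $\int dt/V$ is therefore infinite.
\end{proof}

We finish by exhibiting data. Let $\Sigma$ be the characteristic cone $\{\zeta_\mu\zeta^\mu=0,\ \zeta\ne0\}$, with its invariant measure $d\Sigma$. Let $a^{\mu\nu}\in C_0^\infty(\Sigma)$ be symmetric, with $\zeta_\mu a^{\mu\nu}=0$, and set
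\begin{equation}\label{data}
h_a(z)=\mathrm{Re}\int_\Sigma a(\zeta)\,e^{i\zeta_\mu z^\mu}\,d\Sigma(\zeta).
\end{equation}
Then $\Box h_a=0$ and $W(h_a)=0$, so $Lh_a=0$.

\begin{corollary}
For each such $a$ and all small $t$ there is a geodesically complete Ricci-flat metric on $\R^4$ whose tensor satisfies $\|h-th_a\|_N=O(t^2)$. For suitable $a$ and $t\ne0$, this metric is neither self-dual nor anti-self-dual, and its holonomy group is $SO_0(2,2)$.
\end{corollary}

\begin{proof}
The cone has two nonzero principal curvatures. By stationary phase, an integral of the form \eqref{data} with any amplitude in $C_0^\infty(\Sigma)$ is $O(\rho^{-1})$. This class of integrals is preserved by the fields $Z$. Each member is also a sum of derivatives $\p_\alpha$ of other members, so \eqref{frame} gives $|Z^Ih_a|\lesssim\rho^{-1}\jq^{-2}$ for every $I$. Hence $Z^I\Phi(h_a)$ is bounded outside the wave zone, and $|\p Z^I\Phi(h_a)|\lesssim\jq^{-2}$ by \eqref{dPhi}. So $Z^I\Phi(h_a)$ is bounded everywhere, and $\|h_a\|_{N+1}<\infty$. Theorems \ref{thm1} and \ref{thm3} now apply to $th_a$.

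The linearized curvatures of the $h_a$ at the origin form an $O(2,2)$-invariant subspace of the algebraic Weyl tensors. It is nonzero, as one sees by concentrating $a$ near a plane wave with nonzero curvature. The Weyl tensors form an irreducible representation of $O(2,2)$, so all of them occur. Choose one whose self-dual and anti-self-dual parts are both invertible. For small $t\ne0$ the curvature operator of $g$ at the origin is then invertible on $\Lambda^2$. Its image lies in the holonomy algebra, which is therefore $\mathfrak{so}(2,2)$. Since $\R^4$ is simply connected, the holonomy group is $SO_0(2,2)$.
\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Atanasov, A., Ball, A., Melton, W., Raclariu, A.-M. \& Strominger, A. 2021 $(2,2)$ scattering and the celestial torus. \emph{J. High Energy Phys.} \textbf{07}, 083.

Blagoveshchenskii, A. S. 1964 On the characteristic problem for the ultrahyperbolic equation. \emph{Mat. Sbornik} \textbf{63}, 137--168.

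Christodoulou, D. \& Klainerman, S. 1993 \emph{The global nonlinear stability of the Minkowski space}. Princeton University Press.

Craig, W. \& Weinstein, S. 2009 On determinism and well-posedness in multiple time dimensions. \emph{Proc. R. Soc. A} \textbf{465}, 3023--3046. (arXiv:0812.0210)

Demchenko, M. N. 2024 Existence of a solution to the scattering problem for the ultrahyperbolic equation. (arXiv:2410.20093)

Hintz, P. 2023 Exterior stability of Minkowski space in generalized harmonic gauge. \emph{Arch. Ration. Mech. Anal.} \textbf{247}. (arXiv:2302.13804)

John, F. 1938 The ultrahyperbolic differential equation with four independent variables. \emph{Duke Math. J.} \textbf{4}, 300--322.

Klainerman, S. 1985 Uniform decay estimates and the Lorentz invariance of the classical wave equation. \emph{Comm. Pure Appl. Math.} \textbf{38}, 321--332.

Klainerman, S. \& Sideris, T. C. 1996 On almost global existence for nonrelativistic wave equations in 3D. \emph{Comm. Pure Appl. Math.} \textbf{49}, 307--321.

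Landau, L. D. \& Lifshitz, E. M. 1975 \emph{The classical theory of fields}, 4th edn. Pergamon.

LeBrun, C. \& Mason, L. J. 2007 Nonlinear gravitons, null geodesics, and holomorphic disks. \emph{Duke Math. J.} \textbf{136}, 205--273.

Lindblad, H. \& Rodnianski, I. 2010 The global stability of Minkowski space-time in harmonic gauge. \emph{Ann. of Math.} \textbf{171}, 1401--1477.

Lions, J.-L. 1961 \emph{\'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites}. Springer.

Lupo, D., Morawetz, C. S. \& Payne, K. R. 2007 On closed boundary value problems for equations of mixed elliptic-hyperbolic type. \emph{Comm. Pure Appl. Math.} \textbf{60}, 1319--1348.

Mason, L. 2023 Gravity from holomorphic discs and celestial $Lw_{1+\infty}$ symmetries. \emph{Lett. Math. Phys.} \textbf{113}. (arXiv:2212.10895)

Mourre, E. 1981 Absence of singular continuous spectrum for certain self-adjoint operators. \emph{Comm. Math. Phys.} \textbf{78}, 391--408.

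Stein, E. M. 1993 \emph{Harmonic analysis}. Princeton University Press.

Tegmark, M. 1997 On the dimensionality of spacetime. \emph{Class. Quantum Grav.} \textbf{14}, L69--L75.

\endgroup
\end{document}
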